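\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Lap}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\la}{la}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\polylog}{polylog}

\title{The linear arboricity conjecture up to an additive constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
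\maketitle

\begin{abstract}
The linear arboricity $\la(G)$ of a graph $G$ is the least number of linear forests into which its edges can be partitioned. Akiyama, Exoo and Harary conjectured in 1980 that $\la(G)\le\lceil(\Delta+1)/2\rceil$ whenever $G$ has maximum degree $\Delta$. We prove that $\la(G)\le \Delta/2+C$ for an absolute constant $C$. The best previous error terms were $O(\sqrt{\Delta}\log^4\Delta)$, due to Lang and Postle, and $O(\log |V(G)|)$, due to Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser. More generally, we show that every digraph with in- and out-degrees at most $\Delta$ decomposes into $\Delta+O(1)$ directed linear forests. This is the bound conjectured by Nakayama and P\'eroche, up to an additive constant.
\end{abstract}

\section{Introduction}

A \emph{linear forest} is a vertex-disjoint union of paths. The \emph{linear arboricity} $\la(G)$ of a graph $G$, first studied by Harary \cite{Ha}, is the least number of linear forests into which $E(G)$ can be partitioned. A linear forest has at most two edges at each vertex, so $\la(G)\ge\Delta/2$ if $G$ has maximum degree $\Delta$. For regular graphs the inequality is strict, since paths have endpoints. Akiyama, Exoo and Harary \cite{AEH} conjectured that the resulting bound always suffices.

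\begin{conjecture}[The linear arboricity conjecture]\label{conj}
Every graph $G$ of maximum degree $\Delta$ satisfies $\la(G)\le\lceil(\Delta+1)/2\rceil$.
\end{conjecture}

Alon \cite{Alon} proved that $\la(G)\le\Delta/2+O(\Delta\log\log\Delta/\log\Delta)$. The error term was lowered to $O(\Delta^{2/3}\log^{1/3}\Delta)$ by Alon and Spencer \cite{AS}, to $O(\Delta^{2/3-\alpha})$ by Ferber, Fox and Jain \cite{FFJ}, and to $O(\sqrt\Delta\log^4\Delta)$ by Lang and Postle \cite{LP}. Using P\'osa rotations, Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser \cite{CDGHMM} obtained the error term $O(\log n)$ for graphs on $n$ vertices, and $O(\log\Delta)$ for the fractional relaxation. The conjecture is also known for several classes of graphs; see \cite{CDGHMM,DK} and the references there. Our main result removes the dependence of the error term on both $\Delta$ and $n$.

\begin{theorem}\label{thm:main}
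There is an absolute constant $C$ such that every graph $G$ of maximum degree $\Delta$ satisfies
\[
\la(G)\le\frac{\Delta}{2}+C.
\]
\end{theorem}

We deduce this from a theorem on digraphs. Our digraphs are finite and have no loops or parallel arcs, but they may contain cycles of length two. A \emph{directed linear forest} is a vertex-disjoint union of directed paths. Nakayama and P\'eroche \cite{NP} conjectured that a digraph with in- and out-degrees at most $\Delta$ decomposes into $\Delta+1$ directed linear forests. He, Li, Bai and Sun \cite{HLBS} observed that the complete digraphs on three and five vertices need $\Delta+2$, and suggested that these are the only exceptions. The best general bound was $\Delta+O(\sqrt\Delta\log^4\Delta)$, due to Shi and Hu \cite{SH}.

\begin{theorem}\label{thm:directed}
There is an absolute constant $C$ such that the arcs of every digraph with in- and out-degrees at most $\Delta$ can be partitioned into at most $\Delta+C$ directed linear forests.
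\end{theorem}

\begin{remark}
The constant given by the proof is very large, and we have not computed it. Conjecture~\ref{conj} itself remains open.
\end{remark}

\subsection{The proof scheme}\label{sec:scheme}

A \emph{partial factor} of a digraph is a spanning subdigraph with in- and out-degrees at most one. Its \emph{ends} are the vertices that lack an in-arc or an out-arc, and a \emph{factor} is a partial factor without ends. We identify a digraph with the bipartite graph having a \emph{tail} copy and a \emph{head} copy of each vertex, so that factors are perfect matchings. An arc $e$ has tail $a_e$ and head $b_e$.

By K\H{o}nig's theorem, a $\Delta$-regular digraph splits into $\Delta$ factors. If all their cycles had length $\Omega(\Delta)$, we could destroy them by deleting a subdigraph of bounded degree. We therefore repeatedly remove partial factors with long cycles and very few ends. Suppose that the current degree is $d$.

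First, we label the vertices at random by $\Z_m$, where $m$ is a small power of $d$, and we use only arcs along which the label increases slightly. All cycles then have length $\Omega(m)$. This device comes from \cite{Alon,AS}, and a related random partition underlies \cite{FFJ}. In those arguments the fluctuations of the degrees end up in the error term. We allow the label to increase by $1$ \emph{or} $2$, and we cancel the fluctuations with a flow. This gives a fractional matching that is perfect up to an error $o(1/d)$ at each vertex (Lemma~\ref{lem:label}).

Second, we iterate this on sparser and sparser sets of arcs of a factor, until its cycles have length $\Omega(d)$ (Lemma~\ref{lem:long}). The numbers of ends created in the successive steps form a convergent series.

These two steps lose a constant whenever $d$ halves, which would give an error term $O(\log\Delta)$. However, when $d$ is much smaller than $\Delta$, the remaining digraph has no dense parts on $O(d)$ vertices. The third step uses this to join cycles along random alternating paths (Lemma~\ref{lem:merge}), and it makes the losses summable. All random choices are controlled by the local lemma, so the number of vertices plays no role.

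\medskip\noindent\textbf{Conventions.}
We fix absolute constants
\[
0<\gamma\ll\kappa\ll\beta\ll\lambda\ll\mu\ll1,
\]
then large constants $D_0$ and $g_0$, and then a much larger constant $d_0$. Exponents written $O(1)$ are independent of all of these. Other implicit constants, including the exponent in $\polylog$, may depend on $\gamma,\dots,\mu$. They do not depend on $D_0,g_0,d_0$ until Section~\ref{sec:finish}. The parameters $d$ and $D$ are always assumed to be large.

A vertex set has \emph{density} at most $\sigma$ in a digraph if it contains at most a $\sigma$-fraction of every in-neighborhood and every out-neighborhood. For an edge weighting $w$, we write $w(v,Y)$ for the weight between $v$ and $Y$, $\deg_w(v)$ for the total weight at $v$, and $w(\partial S)$ for the weight of the edges with exactly one endpoint in $S$. If the edges are oriented, $\dv w(v)$ is the weight leaving $v$ minus the weight entering $v$. Unless stated otherwise, edges are oriented from tails to heads. For a function $r$ on the vertices, $r(S)=\sum_{v\in S}r(v)$.

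\section{Auxiliary lemmas}

This section collects our tools. It ends with the statements of the two key lemmas.

\subsection{Probabilistic estimates}

We use the inequalities of Chernoff, Hoeffding and Bernstein freely. We also use McDiarmid's inequality: if changing the $i$th of a set of independent variables changes $X$ by at most $c_i$, then $\Pr[|X-\E X|>u]\le2\exp(-2u^2/\sum c_i^2)$. The next two estimates follow from \cite[Theorem 10.24]{OD} and \cite[Theorem 1.1]{KR}, respectively.

\begin{lemma}[Hypercontractivity]\label{lem:hyper}
Let $x_1,x_2,\dots$ be independent and uniform in $\Z_m$, and let $X$ be a finite sum of functions, each depending on at most two of them. Then $\Pr[|X|>u\sqrt{\E X^2}]\le\exp(-u/(em))$ for all $u\ge2em$.
\end{lemma}

\begin{lemma}[Klein--Rio]\label{lem:KR}
Let $x_1,\dots,x_n$ be independent, and let $X=\max_s\sum_if_{s,i}(x_i)$ be the maximum of finitely many sums. Suppose that each summand has mean zero and absolute value $O(1)$, and that each sum has variance at most $\sigma^2$. Then $\Pr[X>2\E X+u]\le\exp(-\Omega(\min\{u,u^2/\sigma^2\}))$ for all $u>0$.
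\end{lemma}

Consider events determined by finitely many independent variables, and let $|E|$ be the number of variables on which $E$ depends. A family of events is \emph{negligible} (for the parameter $D$) if, for every variable $x$,
\[
\sum_{E\text{ depending on }x}\Pr[E]\exp(2|E|/D^{100})\le D^{-101}.
\]

\begin{lemma}\label{lem:LLL}
With positive probability, all events of $O(1)$ given negligible families are avoided.
\end{lemma}

\begin{proof}
Put $z_E=\Pr[E]\exp(2|E|/D^{100})$. The sum of $z_{E'}$ over the events $E'$ sharing a variable with $E$ is at most $|E|/D^{100}$. Hence $z_E\prod_{E'}(1-z_{E'})\ge\Pr[E]$, and the general Lov\'asz local lemma \cite{AS} applies.
\end{proof}

A family is \emph{local} if each event has probability $\exp(-D^{\Omega(1)})$ and depends on at most $D^{100}$ variables, and each variable affects $D^{O(1)}$ events. Local families are negligible.

\subsection{Flows and rounding}

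The following lemma is the max-flow min-cut theorem, applied after joining a new vertex to every vertex by an edge of capacity $\eta$.

\begin{lemma}\label{lem:flow}
Let $c\ge0$ be an edge weighting of an oriented graph, let $\eta\ge0$, and let $r$ be a function on the vertices. Suppose that $|r(S)|\le c(\partial S)+\eta|S|$ for all $S$. Then there is a real edge weighting $x$ with $|x|\le c$ and $\|r-\dv x\|_\infty\le\eta$.
\end{lemma}

We also use the integrality of flows: the weights of a bipartite graph can be rounded up or down to integers so that every weighted degree is also rounded up or down. The next lemma moves degree errors into a prescribed set.

\begin{lemma}\label{lem:shift}
Let $y$ and $u\ge0$ be weightings of a bipartite graph, let $g$ be a function on its vertices, and put $\epsilon=\deg_y-g$. Let $Y$ be a vertex set with $u_0:=\min_vu(v,Y)>0$, and define the matrix $T(x,v)=\one[x\in Y]\,u(vx)/u(v,Y)$. Then $y$ can be changed by at most $2(\|\epsilon\|_\infty+\|T|\epsilon|\|_\infty)u(e)/u_0$ on each edge $e$ so that
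\[
0\le g-\deg_y\le(T+T^2)|\epsilon|.
\]
The right side vanishes outside $Y$. The columns of $T$ sum to $1$, and its rows sum to at most $\max_v\deg_u(v)/u_0$.
\end{lemma}

\begin{proof}
For all $v$ and $x$, subtract $\epsilon(v)T(x,v)$ from $y(vx)$. The new error is $\epsilon'=-T\epsilon$. Repeat with the positive part $\epsilon'_+$ in place of $\epsilon$. The error becomes $\min\{\epsilon',0\}-T\epsilon'_+$.
\end{proof}

The \emph{deficiency} of a vertex $v$ in a fractional matching $y$ is $1-\deg_y(v)$.

\begin{lemma}\label{lem:round}
Let $y$ be a fractional matching in a bipartite graph, and let $U\ge\log^3d$. Consider a family of vertex sets, each of size at most $d^2$ and total deficiency at most $U$, such that every vertex lies in at most $d^2$ of them. Then the support of $y$ contains a matching that covers all vertices of deficiency zero and misses at most $2U$ vertices of each set.
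\end{lemma}

\begin{proof}
By integrality, round $y$ to multiples of some $2^{-i}\le d^{-2}$. This adds at most $1$ to the deficiency of each set.

Suppose that all weights are multiples of $u=2^{-j}<1$ and that each set has deficiency at most $2U$. Decompose the edges whose weight is an odd multiple of $u$ into closed and open trails, so that each vertex of odd degree ends exactly one open trail. Along each trail add $u$ and $-u$ alternately, starting with an independent random sign. Deficiencies change only at the endpoints of open trails, where they are odd multiples of $u$. So we still have a fractional matching, and each set contains at most $2U/u$ endpoints.

By Hoeffding's inequality, the deficiency of a set grows by more than $\sqrt{Uu}\log d$ with probability $\exp(-\Omega(\log^2d))$. Each such event depends on $d^{O(1)}$ others, so the local lemma avoids them all. The weights are now multiples of $2u$. We iterate until they are integers. The total increase is $1+O(\sqrt U\log d)\le U$.
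\end{proof}

\subsection{Truncated diffusion}

\begin{definition}
Let $3\le M\le D^{3\mu}$. A \emph{$(D,M)$-graph} is an oriented bipartite graph with positive edge weights $\omega$, in which some edges of weight at most $M/D$ are declared \emph{light}, and in which every vertex has at most $D^2$ neighbors, total weight at most $M$, and light weight at least $1/M$.
\end{definition}

Let $\Lap$ be the Laplacian of the underlying weighted graph. The \emph{energy} of a function $g$ is $\langle g,\Lap g\rangle=\sum_{uv}\omega(uv)(g(u)-g(v))^2$. Note that
\begin{equation}\label{eq:grad}
|(\Lap g)(S)|\le2\|g\|_\infty\,\omega(\partial S).
\end{equation}
We shall spread out degree errors by a random walk. To keep the dependencies small, we truncate the walk as Spielman and Teng \cite{ST} do.

\begin{lemma}\label{lem:heat}
For every $(D,M)$-graph and every integer $t$ with $M^2\log^2D\le t\le D$, there are nonnegative matrices $K$ and $\Phi$ with $\mathrm{Id}=K+\Lap\Phi$ such that:
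\begin{enumerate}
\item the columns of $K$ sum to $1$, and the rows of $K$ and $\Phi$ sum to at most $t+1$;
\item every row and column of $K$ and $\Phi$ has at most $D^{14}$ nonzero entries;
\item the rows of $K$ have energy at most $M^{O(1)}/(Dt)$, and the rows of $\Phi$ have energy at most $M^{O(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $P=\mathrm{Id}-\Lap/(2M)$ is symmetric and stochastic, with spectrum in $[0,1]$. Each step of the walk uses a light edge with probability at least $1/(2M^2)$, and a given light edge with probability at most $1/(2D)$. Splitting according to the first light step gives
\[
P^s(u,v)\le(1-1/(2M^2))^s+M^2/D.
\]
Hence $\|P^{\lfloor t/2\rfloor}\one_v\|_2^2\le2M^2/D$. Since $(1-x)x^t\le1/t$ on $[0,1]$, the rows of $P^t$ have energy at most $4M^3/(Dt)$. Put $\Phi_0=(2M)^{-1}\sum_{s<t}P^s$. Since $\Lap\Phi_0=\mathrm{Id}-P^t$, row $v$ of $\Phi_0$ has energy at most $\Phi_0(v,v)\le2M$.

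For a vertex $u$, let $x_0=\one_u$. Given $x_s$, obtain $x_s^\circ$ by replacing all entries smaller than $D^{-10}$ by zero, and let $x_{s+1}=Px_s^\circ$. Define column $u$ of $K$ to be $x_t+\sum_{s<t}(x_s-x_s^\circ)$, and column $u$ of $\Phi$ to be $(2M)^{-1}\sum_{s<t}x_s^\circ$. The identity $\mathrm{Id}=K+\Lap\Phi$ telescopes. Property 1 follows from conservation of mass and $x_s\le P^s\one_u$. The matrix with columns $x_s^\circ$ has row and column sums at most $1$, so it has at most $D^{10}$ nonzero entries in each row and column. This gives Property 2.

Finally, $\|P^s\one_u-x_s\|_\infty\le sD^{-10}$. So the rows of $K-P^t$ and $\Phi-\Phi_0$ have entries of size at most $D^{-8}$ and $\ell^1$-norm at most $2t+2$. Their energy is therefore at most $D^{-6}$, and Property 3 follows.
\end{proof}

\subsection{Cuts in random subgraphs}

Consider the following model of a random subgraph of a $(D,M)$-graph with $M\ge D^\kappa$. We are given independent variables. Each vertex is associated with at most $M$ variables, and each variable with at most $M$ vertices. The variables of $v$ determine whether $v$ belongs to a set $U$, and this happens with the same probability $p\ge1/M$ for all $v$. The variables of the endpoints of an edge $e$ determine a weight $\omega'(e)\in[0,M\omega(e)]$ with $\E\omega'(e)\ge\omega(e)/M$. This weight is zero unless both endpoints lie in $U$, and it equals $\omega(e)/p$ for light edges inside $U$.

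Write $\omega_0$ for the restriction of $\omega$ to the light edges, and put $\vol(S)=\sum_{v\in S}\deg_{\omega_0}(v)$. For a fixed set $Y$, McDiarmid's inequality (with $\sum c_i^2\le M^6/D$) shows that, outside a local family,
\begin{equation}\label{eq:deg}
\omega_0(v,Y\cap U)/p=\omega_0(v,Y)\pm D^{-1/3}\qquad\text{for all }v.
\end{equation}
The next lemma compares all cuts of $\omega'$ with cuts of $\omega$. It is in the spirit of Karger's sampling theorem \cite{Karger}. Its proof describes a set by a small random fingerprint, as in Sapozhenko's container method \cite{Sap}.

\begin{lemma}\label{lem:cuts}
Outside a negligible family, for every $S\subseteq U$ there is a vertex set $S^*$ such that:
\begin{enumerate}
\item $|S\triangle(S^*\cap U)|\le6M\omega'(\partial S)+|S|/D$ and $p\vol(S^*)\le4\vol(S)$;
\item $\omega(\partial S^*)\le M^{O(1)}(\omega'(\partial S)+|S|/D)$;
\item $|\dv\omega'(S^*)-\dv(\E\omega')(S^*)|\le\omega'(\partial S)/M^2+M^{O(1)}|S|/D$.
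\end{enumerate}
\end{lemma}

\begin{proof}
Put $\pi=M^5/D$. For any vertex set $X$, define
\[
X^*=\{v:\omega_0(v,X)>\pi p\deg_{\omega_0}(v)/2\}.
\]
This set does not depend on the random variables. We require that each of $\omega'(\partial X^*)$ and $\dv\omega'(X^*)$ differs from its mean by at most
\begin{equation}\label{eq:finger}
M^{-10}\omega(\partial X^*)+M^{16}|X|.
\end{equation}
Both quantities are signed sums over the edges of $\partial X^*$. McDiarmid's inequality applies with $c_i\le M^3$ and $\sum c_i\le2M^2\omega(\partial X^*)$, so the requirement fails with probability at most $4e^{-M|X|}$. It involves at most $D^5|X|$ variables.

Call $X$ \emph{linked} if it is connected in the cube of the graph. A given variable affects $D^{O(j)}$ linked sets of size $j$, so the failures for linked sets form a negligible family. If $X_1,X_2,\dots$ are the linked components of an arbitrary set $X$, then $X^*$ is the disjoint union of the sets $X_i^*$, and no edge joins two of them. So outside this family the requirement holds for every $X$. We also assume \eqref{eq:deg} with $Y$ the whole vertex set.

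Now fix a nonempty $S\subseteq U$, and put $\sigma_v=\omega_0(v,S)/(p\deg_{\omega_0}(v))$. Form $X$ by keeping each element of $S$ independently with probability $\pi$. Call $v$ \emph{wrong} if $\sigma_v\le1/3$ and $v\in X^*$, or if $\sigma_v\ge3/5$ and $v\notin X^*$. Only the at most $D^2|S|$ neighbors of $S$ can be wrong. By Chernoff's inequality, each is wrong with probability $e^{-\Omega(M^2)}$. So there is a choice with $|X|\le3\pi|S|$ and at most $|S|/D$ wrong vertices. Let $S^*=X^*$.

A vertex of $S\triangle(S^*\cap U)$ that is not wrong has $\omega'$-weight at least $1/(3M)$ in $\partial S$. Also, $\vol(S^*)\le3\vol(S)/p+M|S|/D$. This proves Property 1. Since $\omega'$-degrees are at most $M^2$, it follows that $\omega'(\partial S^*)\le7M^3(\omega'(\partial S)+|S|/D)$. As $\E\omega'\ge\omega/M$, the bound \eqref{eq:finger} now gives
\[
\omega(\partial S^*)\le14M^4\omega'(\partial S)+M^{O(1)}|S|/D.
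\]
This is Property 2, and substituting it in \eqref{eq:finger} gives Property 3.
\end{proof}

\subsection{Random vertex labelling}

The point of the following lemma is that its degree error is much smaller than $1/D$.

\begin{lemma}\label{lem:label}
Let $M=D^\mu$. Consider a $(D,M)$-graph with weights $y$, in which all edges are light and each vertex has at most $MD$ neighbors. Suppose that its vertices are partitioned into blocks of size at most $M$, none of which spans an edge. Let $m\le M$, and let $I\subseteq\Z_m$ contain two consecutive residues. Give the blocks independent uniform labels in $\Z_m$, and let $f(v)$ be the label of the block of $v$. For an edge with tail $a$ and head $b$, put
\[
y'(ab)=\frac m{|I|}\,y(ab)\,\one[f(b)-f(a)\in I].
\]
Then, outside a negligible family, there is a weighting $y^*=(1\pm1/M)y'$ with
\[
|\deg_{y^*}(v)-\deg_y(v)|\le\frac1{MD}\qquad\text{for all }v.
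\]
We may also require $y'(v,Y)=y(v,Y)\pm D^{-1/3}$ for all $v$ and for $O(1)$ given sets $Y$.
\end{lemma}

\begin{proof}
Let $V$ be the vertex set. On $V\times\Z_m$, join $(a,i)$ to $(b,j)$ with weight $\omega=y(ab)/|I|$ whenever $j-i\in I$. This is a $(D,M^2)$-graph. Taking $U=\{(v,f(v)):v\in V\}$ and $p=1/m$ puts us in the model above. Under the identification of $U$ with $V$, we have $\omega'=y'$. Thus \eqref{eq:deg} gives the last assertion. In particular, $r=\dv(y'-y)$ satisfies $\|r\|_\infty\le D^{-1/3}$.

We first show that, for every $S\subseteq V$,
\begin{equation}\label{eq:dom}
y(\partial S)\le M^{O(1)}(y'(\partial S)+|S|/D).
\end{equation}
Take $S^*$ from Lemma~\ref{lem:cuts}. Call $v$ \emph{split} if $S^*$ contains some but not all of its $m$ copies. In that case $S^*$ separates $(v,i)$ from $(v,i+1)$ for some $i$. By the assumption on $I$, these two copies have a common neighbor above each neighbor of $v$. So the copies of $v$ meet weight at least $M^{-2}$ of $\partial S^*$, and there are at most $2M^2\omega(\partial S^*)$ split vertices. Let $S_0$ be the set of vertices with all their copies in $S^*$. Each edge of $\partial S_0$ either meets a split vertex or has all its copies in $\partial S^*$. Each vertex of $S\triangle S_0$ is either split or lies in $S\triangle(S^*\cap U)$. Properties 1 and 2 of Lemma~\ref{lem:cuts} now give \eqref{eq:dom}.

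Apply Lemma~\ref{lem:heat} to $y$ with $t=\lceil M^{C}\rceil$, where $C$ is a large absolute constant. If $g$ is row $v$ of $K$, then
\[
(Kr)(v)=\sum_{ab}(y'(ab)-y(ab))(g(a)-g(b)).
\]
Group the terms according to the unordered pair of blocks containing $a$ and $b$. Each group has mean zero given either of its two labels, so distinct groups are orthogonal. A group has at most $M^2$ terms, and $y'(ab)$ has variance at most $m\,y(ab)^2\le(M^2/D)y(ab)$. By the bound on the energy of $g$,
\[
\E\,(Kr)(v)^2\le M^{O(1)}/(D^2t).
\]
If $C$ is large enough, Lemma~\ref{lem:hyper} shows that $\|Kr\|_\infty\le1/(2MD)$ outside a local family.

Since $r=Kr+\Lap\Phi r$ and $\|\Phi r\|_\infty\le(t+1)D^{-1/3}$, we obtain from \eqref{eq:grad} and \eqref{eq:dom} that
\[
|r(S)|\le\frac{|S|}{2MD}+M^{O(1)}D^{-1/3}\Big(y'(\partial S)+\frac{|S|}D\Big)\le\frac{y'(\partial S)}M+\frac{|S|}{MD}.
\]
Lemma~\ref{lem:flow} completes the proof.
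\end{proof}

\subsection{Restoring regularity}\label{sec:regular}

A digraph with in- and out-degrees at most $d$ can be \emph{completed} to a $d$-regular digraph as follows. Pair the missing out-arcs with the missing in-arcs, and take copies of the digraph indexed by $\Z_N$ for a large $N$. For the $j$th pair $(a,b)$, add the arcs from $(a,i)$ to $(b,i+x_j)$ for all $i$, where the $x_j$ are distinct and nonzero. Whenever we do this, we also copy all sets and partial factors constructed so far.

\begin{lemma}\label{lem:trim}
Let $G$ have all in- and out-degrees in $\{d-1,d,d+1\}$, and let $X$ contain all vertices with in- or out-degree $d+1$. Suppose that $X$ has density at most $\sigma$, where $\sigma\ge d^{-1/2}$, and that $Z\supseteq X$ has density at most $1/10$. Then there are a set $X'$ of density $O(\sigma)$, disjoint from $Z$, and a set of arcs between $X$ and $X'$ of maximum degree $O(1)$, whose deletion leaves all in- and out-degrees at most $d$.
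\end{lemma}

\begin{proof}
We may assume that $\sigma\le1/10$. Put each vertex outside $Z$ in $X'$ independently with probability $10\sigma$. By Chernoff's inequality and the local lemma, we can ensure that each in- and out-neighborhood contains between $5\sigma d$ and $20\sigma d$ vertices of $X'$. By Hall's theorem, $X$ can be matched into $X'$ along out-arcs, and also along in-arcs. Delete both matchings.
\end{proof}

\subsection{Avoiding short cycles}

We now state the two key lemmas. They are proved in Appendices~\ref{app:long} and~\ref{app:merge}. Given a labelling $f$ by $\Z_m$, call an arc $ab$ \emph{forward} if $f(b)-f(a)\in\{1,2\}$, and \emph{far} if $f(b)-f(a)$ has distance more than $m/10$ from $0$ in $\Z_m$.

\begin{lemma}\label{lem:long}
Let $D_0\le D_*\le\sqrt d$, $m=\lceil d^{2\lambda}\rceil$ and $B=\lceil d^{2\gamma}\rceil$. Let $G$ be a digraph with in- and out-degrees in $\{d,d+1\}$, labelled by $\Z_m$, and let $Z$ have density at most $1/100$ in $G$. Let $F_1,\dots,F_B,H$ be arc-disjoint spanning subdigraphs of $G$. Suppose that each $F_i$ is a factor consisting of forward arcs, that $H$ has in- and out-degrees $d/2+O(1)$, and that each arc of $H$ is forward or far. Then there are arc-disjoint partial factors $F_i'\subseteq F_i\cup H$ such that:
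\begin{enumerate}
\item every cycle of every $F_i'$ has length at least $d/(4D_*)$;
\item the arcs of $\bigcup_i(F_i\setminus F_i')$ have distinct tails and distinct heads;
\item the set of all ends of the $F_i'$ is disjoint from $Z$ and has density $O(BD_*^{-\gamma}/d)$ in $G$.
\end{enumerate}
\end{lemma}

We measure the local sparsity of a digraph $H$ by
\[
q(H)=\max_v\sum_{v'}|N^+(v)\cap N^+(v')|^2.
\]
The sum counts the closed walks $v\to u\leftarrow v'\to u'\leftarrow v$. A \emph{fractional transversal} of a family of arc-disjoint partial factors is a nonnegative weighting of their arcs that gives weight at least $1$ to each cycle of each partial factor. Its \emph{load} is the largest total weight at a vertex.

\begin{lemma}\label{lem:merge}
Let $H$ be an $h$-regular digraph with $d^{1-\gamma}\le h\le d$ and $q(H)\le h^4/L$. Let $F_1,F_2,\dots$ be at most $d$ partial factors on $V(H)$, arc-disjoint from each other and from $H$. Extend each $F_c$ to a permutation $\bar F_c$ of $V(H)$ by adding virtual arcs. Suppose that the cycles of $F_c$ have length at least $\ell_c\in[d^{0.95},d]$, and that $\ell_cg_c=O(L)$, where $d^\gamma\ge g_1\ge g_2\ge\dots\ge g_0$. Put
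\[
s_c=\lceil g_c^{1/100}\rceil,\qquad\rho_c=2\log g_c/\ell_c.
\]
Let $Y$ be a vertex set such that, for all $v$,
\begin{equation}\label{eq:zeta}
\sum_c\rho_c\big(\one[\bar F_c(v)\in Y]+\one[\bar F_c^{-1}(v)\in Y]\big)\le\zeta,
\end{equation}
and put $\theta_c=1/s_c+\zeta+\sum_{c'\le c}\rho_{c'}/s_{c'}$. Then there are arc-disjoint partial factors $F_c'\subseteq F_c\cup H$ such that:
\begin{enumerate}
\item at each vertex, at most $d^{1/4}$ arcs are added or removed in total;
\item each vertex is a new end (an end of $F_c'$ that has lost its in-arc or out-arc) for at most one $c$, and the set of new ends avoids $Y$ and has density $O(\zeta+\sum_c\rho_c/s_c+d^{-1/4})$ in $H$;
\item the $F_c'$ have a fractional transversal of load $O(\sum_c\rho_c\theta_c+\zeta+d^{-1/8})$.
\end{enumerate}
\end{lemma}

\section{Proofs of main results}

Every graph of maximum degree $\Delta$ has an orientation with in- and out-degrees at most $\lceil\Delta/2\rceil$. So Theorem~\ref{thm:main} follows from Theorem~\ref{thm:directed}. To prove the latter, we may assume that the digraph is $\Delta$-regular and that $\Delta>d_0$.

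We maintain a regular digraph $G$ of unused arcs, a family of partial factors, a set of \emph{discarded} arcs, and two vertex sets $Z$ and $Y$, both initially empty. The sets $Z$ and $Y$ record where arcs have been discarded. The process runs in \emph{epochs}. An epoch that starts at degree $d_1>d_0$ consists of \emph{rounds}, which are repeated until the degree is at most $d_1^{1-\gamma/2}$, followed by one application of Lemma~\ref{lem:merge}. We stop after the first epoch that ends at degree at most $d_0$. Put
\[
g(d)=\min\{\Delta/d,\,d^\gamma\},\qquad D_*(d)=\max\{D_0,\,(\log g(d))^{2/\gamma}\}.
\]
We check in Section~\ref{sec:epoch} that $Z$ always has density at most $1/100$.

\subsection{One round}

Let $G$ be $d$-regular. Put $m=\lceil d^{2\lambda}\rceil$, $B=\lceil d^{2\gamma}\rceil$, $M=d^\mu$ and $D_*=D_*(d)$. Let $r$ be the largest multiple of $B$ that is at most $(1-3/M)2d/m$. The round removes $r$ partial factors.

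By Chernoff's inequality and the local lemma, choose a set $S$, disjoint from $Z$, with between $d/(2m^2)$ and $2d/m^2$ vertices in each in- and out-neighborhood. Label the vertices at random by $\Z_m$. We use Lemma~\ref{lem:label} with $D=d$ and $y\equiv1/d$, where the two copies of a vertex form a block. We apply it to the forward arcs and to the far arcs, with the given sets $V(G),S,Z,Y$. This yields weightings $y_1^*$ and $y_2^*$.

Let $G^-$ consist of the arcs that are not forward. We also require
\begin{equation}\label{eq:q}
q(G^-)\le(1-8/m+O(m^{-2}))\,q(G)+O(d^{2.6}).
\end{equation}
To see that we can, fix $v$ and its label. All but $2d^2$ of the closed walks counted at $v$ have four distinct vertices. The four arcs of such a walk are forward with probability $2/m$ each, pairwise independently. McDiarmid's inequality, with $c_i\le3d^2$ and $\sum c_i\le3d^3$, gives \eqref{eq:q} outside a local family. Fix a labelling with all these properties, using Lemma~\ref{lem:LLL}.

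Round $(d/2)y_2^*$, whose entries are at most $1$, to obtain a digraph $H$ of far arcs with degrees $d/2+O(1)$. Next apply Lemma~\ref{lem:shift} with $y=u=y_1^*$, target degrees $1$, and the set $S$. This gives a fractional matching with weights at most $(1+2/M)m/(2d)\le1/r$. Its deficiencies vanish outside $S$ and are $O(m^4/(Md))<1/r$ on $S$. Multiply it by $r$ and round. We obtain a digraph $R$ of forward arcs whose in- and out-degrees are $r$, except that they may be $r-1$ on $S$.

Complete $R$ as in Section~\ref{sec:regular}, taking $m\mid N$ and adding $i$ to all labels in the $i$th copy. The shifts $x_j$ can then be chosen so that the new arcs are forward. Add these arcs to $G$, and add $S$ to $Z$.

Split $R$ into $r$ factors, and process them in batches of $B$ using Lemma~\ref{lem:long}. After each batch, remove from $H$ the arcs that were used, add to $H$ the arcs that were released by the factors, and add the ends to $Z$. The released arcs are forward. A degree of $H$ changes only when its vertex becomes an end, and then only by one. Since that vertex enters $Z$, this happens at most once. So Lemma~\ref{lem:long} applies to every batch.

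After the $r$ partial factors are removed from $G$, all degrees are $d-r$ or $d-r+1$. The larger value occurs only on $S$ and on the ends, which together have density $O((r/d)D_*^{-\gamma})$. Apply Lemma~\ref{lem:trim}, discard the deleted arcs, and add $X'$ to $Z$. Complete what remains to a $(d-r)$-regular digraph $G'$. This ends the round.

At each vertex, only $O(r/B)$ arcs of $G'$ lie outside the copies of $G^-$. Indeed, there are $O(d/(mM)+B+d^{2/3})$ forward arcs outside $R$, there are $O(r/B)$ released arcs, and there are $O(1)$ new arcs. Moreover, a neighborhood with $x$ vertices in the old set $Z$ retains at most $(1-2/m)x+d^{2/3}$ of them in $G^-$, and likewise for $Y$. Since $r/d\le2/m$, the effect of the round is as follows.
\begin{enumerate}
\item[(R1)] The density of $Z$ grows by $O((r/d)D_*(d)^{-\gamma})$. The same bound holds during the round.
\item[(R2)] The density of $Y$ grows by $O((r/d)d^{-2\gamma})$.
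\item[(R3)] $q(G')/(d-r)^4\le q(G)/d^4+O((r/d)d^{-1-2\gamma})$.
\end{enumerate}
For (R3) we used \eqref{eq:q}, the bound $q(G)\le d^3$, and the fact that $O(r/B)$ extra arcs per vertex create $O(d^2r/B)$ closed walks at each vertex.

The sum of $r/d$ over the rounds with $d$ in a given dyadic range is $O(1)$. Therefore, for every $j\ge0$,
\begin{equation}\label{eq:sum}
\sum_{\text{rounds with }2^j\le g(d)<2^{j+1}}\frac rd=O(1).
\end{equation}

\subsection{The end of an epoch}\label{sec:epoch}

Suppose that the epoch started at degree $d_1$ and has reached degree $h$, so that $d_1^{1-\gamma/2}/2\le h\le d_1^{1-\gamma/2}$. For a partial factor $F_c$ made in this epoch, in a round of degree $d_c$, put $g_c=g(d_c)$ and $\ell_c=d_c/(4D_*(d_c))$. We apply Lemma~\ref{lem:merge}, with $d=d_1$ and $H=G$, to those $F_c$ with $g_c\ge g_0$, listed in decreasing order of $g_c$.

We then remove the used arcs from $G$ and return the released ones to it. Each vertex has at most one virtual in-arc and one virtual out-arc in total, so all degrees are $h\pm1$. The value $h+1$ occurs only on the set $X$ of new ends. Apply Lemma~\ref{lem:trim} with $X\cup Y$ in the role of $Z$, discard the deleted arcs, and complete to an $h$-regular digraph. In every epoch \emph{except the first}, add $X\cup X'$ to $Y$.

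We check by induction that all these steps are legitimate. Arcs are discarded at a vertex on at most three occasions: in the round in which it enters $Z$, at the end of the first epoch, and when it enters $Y$. So each vertex meets $O(1)$ discarded arcs, and it receives $O(1)$ arcs from completions during the whole process.

The end of an epoch adds $O(d_1^{1/4})$ arcs to $G$ at each vertex. This increases densities by $O(h^{-1/2})$ and $q(G)/h^4$ by $O(h^{-3/2})$. Hence, by (R1) and \eqref{eq:sum}, the density of $Z$ is always
\[
O\Big(\sum_{j\ge1}\min\{D_0^{-\gamma},j^{-2}\}+d_0^{-1/3}\Big),
\]
which is less than $1/100$ for large $D_0$ and $d_0$. Initially $q(G)\le\Delta^3$. So (R3) gives $q(G)/d^4=O(1/\Delta+d^{-1-2\gamma})$ whenever the degree is $d$. We may therefore take $L=\Omega(\min\{\Delta,d_1^{1+\gamma}\})$, and $\ell_cg_c=O(L)$ as required. Note also that $\rho_c\le\polylog(g_c)/d_c$. By \eqref{eq:sum},
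\begin{equation}\label{eq:theta}
\sum_{c'\le c}\rho_{c'}/s_{c'}=O(g_c^{-1/200})\qquad\text{and}\qquad\theta_c=O(g_c^{-1/200}+\zeta).
\end{equation}

In the first epoch, $Y=\emptyset$ and $\zeta=0$. The new ends have density $O(g_0^{-1/200}+d_1^{-1/4})$, so Lemma~\ref{lem:trim} applies. By \eqref{eq:sum} and \eqref{eq:theta}, the fractional transversal has load $O(1)$.

In a later epoch, $d_1\le\Delta^{1-\gamma/2}$, and so every $g_c$ is at least $d_1^{\gamma/2}\ge g_0$. We claim that $Y$ has density at most $d_1^{-\gamma/400}$ at the start of the epoch. This is trivial for the second epoch. Suppose that it holds for the present one. By (R2), the density is $O(d_1^{-\gamma/400})$ throughout the rounds.

Consider the $\bar F_c$ with $d_c$ in one dyadic range. Apart from $O(1)$ arcs at each vertex, they are arc-disjoint subdigraphs of the (copied) digraph $G$ from the first round in that range. Summing over the ranges, we see that \eqref{eq:zeta} holds with $\zeta=d_1^{-\gamma/400}\polylog d_1$. By \eqref{eq:theta}, the density of the new set $Y$ and the load of the fractional transversal are both at most
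\[
d_1^{-\gamma/400}\polylog d_1\le h^{-\gamma/400}.
\]
This justifies the use of Lemma~\ref{lem:trim} and proves the claim for the next epoch. Since $h$ at least halves in each epoch, the loads have a bounded sum.

\subsection{Proof of Theorem~\ref{thm:directed}}\label{sec:finish}

When the process stops, all arcs are partitioned into at most $\Delta$ partial factors, the discarded arcs, and a digraph of degree at most $d_0$. A partial factor to which we did not apply Lemma~\ref{lem:merge} has $d_c>\Delta/g_0$, so its cycles have length $\Omega(\Delta)$. Give its arcs weight $O(1/\Delta)$ each. Together with the weights from Lemma~\ref{lem:merge}, this gives a fractional transversal of all the partial factors with load $O(1)$.

We round it by the method of Beck and Fiala \cite{BF}. The cycles are arc-disjoint, so we may assume that each has weight exactly $1$ and that all other arcs have weight $0$. Suppose that $N>0$ arcs have weight in $(0,1)$. They lie on at most $N/2$ cycles, and at most $2N/5$ vertices meet five or more of them. So we can change these $N$ weights, keeping the totals on those cycles and at those vertices fixed, until one more weight is $0$ or $1$. Repeating this, we select one arc from each cycle, and the total at each vertex grows by at most $4$.

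Deleting the selected arcs turns the partial factors into directed linear forests. The selected, discarded and unused arcs form a digraph of bounded degree, which splits greedily into $O(1)$ matchings. Restricting to one copy of the original digraph completes the proof. \qed

\appendix

\section{Proof of Lemma~\ref{lem:long}}\label{app:long}

We work on $B$ disjoint copies of $V(G)$, the $i$th of which carries $F_i$ and a copy of $H$. Let $F$ be the union of the current partial factors. We keep a shrinking set $W\subseteq F$ of original arcs, which are the only arcs that may still be removed. We also keep a weighting $w$ of the bipartite graph on $\{a_e:e\in W\}$ and $\{b_e:e\in W\}$, supported on arcs of $H$. We write $Z$ also for the set of vertices lying above $Z$. A \emph{test} is the set of tails and heads lying above one in- or out-neighborhood of $G$. Each vertex belongs to $O(d)$ tests.

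\begin{definition}
Let $\Lambda=\lceil D^\lambda\rceil$. The triple $(F,W,w)$ is a \emph{$(D,\ell,\delta)$-frame} if the following hold.
\begin{enumerate}
\item[(F1)] The positive weights are $(1\pm\delta)/D$, all degrees are $1\pm\delta$, and $w(v,Z)\le\delta$ for all $v$. Also, $|\deg_w(a_e)-\deg_w(b_e)|\le D^{\beta-1}$ for all $e\in W$.
\item[(F2)] Each test contains at most $5(1+\delta)BD$ tails and heads of arcs of $W$.
\item[(F3)] Distinct arcs of $W$ are at distance at least $\ell$ along $F$, and every cycle of $F$ contains at least $\Lambda$ arcs of $W$.
\item[(F4)] If $e,e'\in W$ (possibly equal) lie on a path in $F$ that contains at most $\Lambda$ arcs of $W$, then $w(a_eb_{e'})=0$.
\end{enumerate}
\end{definition}

Initially, take $W=F$ and $D=d/2$. Since all arcs of $F$ are forward, its cycles have length at least $m/2\ge\Lambda$. The labels on a path with at most $\Lambda$ arcs differ by at most $2\Lambda<m/10$. So an arc of $H$ between two vertices of such a path is forward, and it leads one or two steps ahead along $F$. There are $O(1)$ such arcs at each vertex. Give them weight $0$, and give all other arcs of $H$ weight $1/D$. This is a $(d/2,1,1/20)$-frame.

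\begin{proposition}\label{prop:step}
Consider a $(D,\ell,\delta)$-frame with $D_0\le D\le d$ and $\delta\le1/10$. Put
\[
k=\lceil D^\kappa\rceil,\qquad p=(1-k^{-1/2})/k,\qquad\eps=D^{-\gamma}.
\]
There are disjoint sets $X,X^+\subseteq W$ and a $(pD,(k-1)\ell,\delta+O(\eps))$-frame $(F',X^+,w^+)$ with $F\setminus X\subseteq F'\subseteq F\cup H$. The tails and heads covered by $F$ but not by $F'$ avoid $Z$, and each test contains $O(\eps B)$ of them. For the initial frame, we can also ensure that the arcs of $X\cup X^+$ have distinct tails and distinct heads in $G$.
\end{proposition}

\begin{proof}[Proof of Lemma~\ref{lem:long}]
Apply Proposition~\ref{prop:step} repeatedly until $D<D_*$. The values of $\eps$ and $k^{-1/2}$ increase at least geometrically. So $\sum\eps=O(D_*^{-\gamma})$, the parameter $\delta$ stays below $1/10$, and $\ell D\ge(d/2)\prod(1-2k^{-1/2})\ge d/4$. This gives Properties 1 and 3. All removed arcs lie in the set $X\cup X^+$ of the first step, which gives Property 2. Each added arc has the same tail as a removed arc of the same factor, so no arc of $H$ is used twice.
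\end{proof}

We prove Proposition~\ref{prop:step} in four steps. Write $D'=pD$.

\subsection*{Step 1: Choosing evenly spaced arcs}

List the arcs of $W$ in order along each component of $F$. On paths, extend the list by $k^4$ fictitious positions in both directions. Mark each position independently with probability $k^{-2}$. \emph{Pick} a position if the distance back to the nearest mark at or before it belongs to $\{k,2k,\dots,k^3\}$. Picked positions are at least $k$ apart. Cycles have at least $\Lambda>k^4$ positions, so every real position, and its predecessor, is picked with the same probability
\[
p_0=\sum_{j=1}^{k^2}k^{-2}(1-k^{-2})^{jk}=(1+O(1/k))/k.
\]

For the initial frame, cancel a pick if it or its successor has the same tail or the same head in $G$ as a pick of another factor or the successor of such a pick. Given the pick, this has probability at most $8Bp_0=o(k^{-1/2})$. In all cases, use independent equalizing coin flips to cancel further picks, so that each position is picked with probability exactly $p$.

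Let $X$ be the set of arcs in picked positions, and $X^+$ the set of arcs immediately following picked positions in the list. Membership in either set depends on at most $k^5$ variables, and each variable affects at most $k^6$ arcs. By McDiarmid's inequality, the following hold outside negligible families.
\begin{itemize}
\item Any $\lfloor\Lambda/3\rfloor$ consecutive arcs of $W$ include at least $p\Lambda/4$ arcs of $X$.
\item Both $X$ and $X^+$ satisfy (F2) with the parameters $D'$ and $\delta+\eps$.
\end{itemize}
The first family is local. In the second, each event has probability at most $\exp(-B\sqrt D)$ and involves at most $BD^2$ variables, and each variable affects $d^{O(1)}$ events. This family is negligible because $B\ge d^{2\gamma}$.

\subsection*{Step 2: Rebalancing the weights}

We find a weighting $w_X$ on the endpoints of $X$ that satisfies (F1) with the parameters $D'$ and $\delta+O(\eps)$. Let $M=k^{20}$. Delete the edges of $w$ whose endpoints depend on a common variable; there are at most $M$ at each vertex. Regard the remaining edges as light. For each $e\in W$, add an edge directed from $b_e$ to $a_e$ with weight $\deg_w(a_e)$. This is a $(D,M)$-graph $\omega$ with $\|\dv\omega\|_\infty=O(D^{\beta-1})$.

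Let $U$ be the set of tails and heads of arcs of $X$. Put $\omega'=\omega/p$ on the light edges inside $U$, and $\omega'=\omega$ on the added edges inside $U$. Then $\E\omega'=p\omega$. By \eqref{eq:deg}, $\|\dv\omega'\|_\infty=O(D^{-1/3})$. For $S\subseteq U$, Properties 1 and 3 of Lemma~\ref{lem:cuts} give $p|S^*|=O(|S|)$ and
\begin{align*}
|\dv\omega'(S)|&\le|\dv\omega'(S^*)|+O(D^{-1/3})\,|S\triangle(S^*\cap U)|\\
&\le\omega'(\partial S)/M+O(D^{\beta-1})|S|.
\end{align*}
By Lemma~\ref{lem:flow}, we can change $\omega'$ by factors $1\pm1/M$ so that its divergence is $O(D^{\beta-1})$ everywhere. Let $w_X$ be the resulting weighting of the light edges. Its degrees at $a_e$ and $b_e$ differ by $O(D^{\beta-1})\le(D')^{\beta-1}/2$. The other parts of (F1) follow from \eqref{eq:deg}.

The same argument gives a weighting $w_{X^+}$. By Lemma~\ref{lem:LLL}, we may fix an outcome for which Steps 1 and 2 succeed.

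\subsection*{Step 3: Cutting the cycles}

Put
\[
\rho=\Lambda^{-1/2},\qquad\tau=\rho^{1/4},\qquad t=\lceil D'\sqrt\rho\,\rceil,
\]
and let $J$ contain each arc of $X$ independently with probability $\rho$. We construct a fractional matching on the endpoints of $X$ that avoids $J$ and has very small deficiency. From now on, negligible families refer to the parameter $D'$. Outside a local family,
\begin{equation}\label{eq:hit}
\text{any $\lfloor\Lambda/3\rfloor$ consecutive arcs of $W$ include an arc of $J$.}
\end{equation}

Let $\omega$ now consist of the light edges $w_X$ and the arcs of $X$ with weight $1$, all directed from tails to heads. This is a $(D',3)$-graph, and we take $K$ and $\Phi$ from Lemma~\ref{lem:heat}. Obtain $\omega'$ from $\omega$ by deleting $J$. Lemma~\ref{lem:cuts}, with $U$ the whole vertex set and $M=k^{20}$, shows that outside a negligible family
\begin{equation}\label{eq:dom2}
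\omega(\partial S)\le\omega(\partial S^*)+3|S\triangle S^*|\le k^{O(1)}(\omega'(\partial S)+|S|/D')\qquad\text{for all }S.
\end{equation}

For $e\in X$ put $c_e=1-\tau\deg_{w_X}(a_e)$. Start with the weighting that equals $\tau w_X$ on the light edges and $c_e$ on each $e\in X$. Its degrees are $1\pm\tau D^\beta/D'$. For each $e\in J$, set the weight of $e$ to zero, and add total weight $c_e$ to the light edges at $a_e$ and to those at $b_e$, in proportion to $w_X$. Call the result $y$. Let $r=\deg_y-1$ on tails and $r=1-\deg_y$ on heads. Then
\[
r=r_0+\sum_{e\in J}\nu_e,\qquad\|r_0\|_\infty\le\frac{\tau D^\beta}{D'},\qquad
\nu_e(v)=c_e\Big(\frac{w_X(vb_e)}{\deg_{w_X}(b_e)}-\frac{w_X(a_ev)}{\deg_{w_X}(a_e)}\Big).
\]
We have $\|\nu_e\|_1\le2$ and $\|\nu_e\|_\infty=O(1/D')$. Up to the factor $c_e$, the number $\langle\nu_e,g\rangle$ is the average change of $g$ along a three-edge path with middle edge $e$. So for all $g$ and $S$,
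\begin{equation}\label{eq:nu}
\sum_{e\in X}\langle\nu_e,g\rangle^2=O(\langle g,\Lap g\rangle),\qquad\sum_{e\in X}|\nu_e(S)|=O(\omega(\partial S)).
\end{equation}

Let $\nu=\sum_{e\in X}(\one[e\in J]-\rho)\nu_e$. By Lemma~\ref{lem:heat} and \eqref{eq:nu}, each of $\nu(v)$ and $(\Phi\nu)(v)$ is a sum of independent centered terms of size $O(\sqrt\rho)$, with variance $O(\rho)$. By Bernstein's inequality, outside a local family we have $\|\nu\|_\infty,\|\Phi\nu\|_\infty\le\rho^{1/3}$. Then also $\|K\nu\|_\infty=O(\rho^{1/3})$.

We next control $K\nu$ on the tests. Let $T$ be the matrix of Lemma~\ref{lem:shift} for the weighting $w_X$ and the complement of $Z$. Its row and column sums are at most $2$. For a test $N$, put $\alpha=(T+T^2)^{\mathsf T}\one_N$, so that $\|\alpha\|_\infty\le2$ and $\|\alpha\|_1=O(BD')$. Consider
\[
A_N=\sum_v\alpha(v)|(K\nu)(v)|=\max_{s}\sum_{e\in X}(\one[e\in J]-\rho)\langle\nu_e,K^{\mathsf T}s\rangle,
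\]
where the maximum is over the vectors $s$ with $|s|=\alpha$. By \eqref{eq:nu}, $(K\nu)(v)$ has standard deviation $O(\sqrt{\rho/(D't)})=O(\rho^{1/4}/D')$. Hence $\E A_N=O(\rho^{1/4}B)$, and each sum in the maximum has variance $O(\sqrt\rho\,B^2)$. Moreover, $\|K^{\mathsf T}s\|_\infty\le2$ and $\|K^{\mathsf T}s\|_1=O(BD^2)$. So the summands are $O(1)$, and by \eqref{eq:nu} the variance is also $O(BD^2)$. Lemma~\ref{lem:KR} gives
\[
\Pr[A_N>\eps B]\le e^{-\Omega(x)},\qquad x=\min\big\{\eps B,\ \eps^2\max\{\rho^{-1/2},B/D^2\}\big\}.
\]
Here $x\ge B/D^3$. Also $x\ge d^{\Omega(1)}$, because $\eps B\ge d^\gamma$ and $\max\{D^{\lambda/5},B/D^3\}\ge B^{\lambda/20}$. Each of these events involves at most $BD^{20}$ variables, and each variable affects $d^{O(1)}$ of them. So they form a negligible family. Fix $J$ avoiding all the families of this step.

Now $r-K\nu=r_0+\rho\sum_{e\in X}\nu_e+\Lap\Phi\nu$. By \eqref{eq:grad}, \eqref{eq:nu} and \eqref{eq:dom2}, and since $k^{O(1)}\rho^{1/3}=o(\tau)$,
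\[
|(r-K\nu)(S)|\le O(\rho^{1/3})\,\omega(\partial S)+\frac{\tau D^\beta}{D'}|S|\le\frac\tau4\,\omega'(\partial S)+\frac{2\tau D^\beta}{D'}|S|.
\]
By Lemma~\ref{lem:flow}, we can change $y$ by at most $\tau\omega'/4$ so that $|\deg_y-1|\le|K\nu|+2\tau D^\beta/D'$. Then we apply Lemma~\ref{lem:shift} with the matrix $T$, which changes the light edges by $O(\rho^{1/3})w_X$.

The result is a fractional matching $y$ that vanishes on $J$ and satisfies $\tau w_X/2\le y\le3w_X$ on the light edges. Its deficiency is zero on $Z$. Its total deficiency on a test $N$ is at most $A_N+O(\tau D^\beta B)=O(\eps B)$.

\subsection*{Step 4: Reconnecting the pieces}

By \eqref{eq:hit} and (F3), every component of $F\setminus J$ is a path. Together with the adjacent arcs of $J$, it forms a path containing at most $\Lambda$ arcs of $W$. Use these components as blocks. By (F4), no block spans an edge of $w$. Label the blocks at random by $\Z_{m'}$, where $m'=\Lambda^2$. We apply Lemma~\ref{lem:label} twice to this labelling, with the parameters $D'$ and $M=(D')^\mu$ and the given set $Z$ and its complement:
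\begin{itemize}
\item to the light part of $y$, with $I=\{1,2\}$, obtaining $y^*$;
\item to $w_{X^+}$, with $I$ the set of residues at distance more than $2\Lambda$ from $0$, obtaining $w^+$.
\end{itemize}
By Lemma~\ref{lem:LLL}, some labelling works for both.

Every vertex sends $y^*$-weight at least $\tau/5$ outside $Z$. Apply Lemma~\ref{lem:shift} to $y^*$, with $u=y^*$, the complement of $Z$, and the light degrees of $y$ as targets. Keep the weights of $y$ on $X\setminus J$. We obtain a fractional matching whose deficiency is zero on $Z$ and exceeds that of $y$ by $O(\tau^{-2}/(MD'))$ at each vertex. Its total deficiency on each test is still $O(\eps B)$, and $\eps B\ge d^\gamma$. Lemma~\ref{lem:round} gives a matching in its support that covers $Z$ and misses $O(\eps B)$ vertices of each test. Let $F'$ be the union of $F\setminus X$ and this matching.

It remains to check that $(F',X^+,w^+)$ is a frame. The positive weights of $w^+$ are $(1+O(1/\Lambda))w_{X^+}$, and its degrees are within $1/(MD')$ of those of $w_{X^+}$. With the last assertion of Lemma~\ref{lem:label}, this gives (F1). We obtained (F2) in Step 1.

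An old arc of $F'$ lies in a component of $F\setminus J$, so it preserves the label. A new arc increases the label by $1$ or $2$. Hence every cycle of $F'$ contains at least $m'/2\ge\Lambda$ new arcs. A new arc enters the head of some $e\in X$. From there $F'$ follows $F$ through the next arc of $W$, if there is one, and that arc belongs to $X^+$. So every cycle of $F'$ contains at least $\Lambda$ arcs of $X^+$. After an arc of $X^+$, the next arc of $X\cup X^+$ along $F$ is at distance at least $(k-1)\ell$, and $F'$ agrees with $F$ until then. This proves (F3).

Finally, consider a path in $F'$ that begins and ends with arcs of $X^+$ and contains at most $\Lambda$ of them. By the previous paragraph, it contains at most $\Lambda$ new arcs. So the labels on it differ by at most $2\Lambda$, and (F4) follows from the choice of $w^+$. This proves Proposition~\ref{prop:step}. \qed

\section{Proof of Lemma~\ref{lem:merge}}\label{app:merge}

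We switch along short random alternating walks. Such walks were used by Goel, Kapralov and Khanna \cite{GKK} to find perfect matchings in regular bipartite graphs. We refer to the indices $c$ as colors, and we omit $c$ when it is fixed. Put $\ell^*=s\ell$, and note that
\begin{equation}\label{eq:small}
(\ell^*/L)^{1/4}=O(s^{-24}),\qquad\rho\le d^{-0.94},\qquad\sum_c\rho_c\le d^{0.06}.
\end{equation}

\subsection*{The random switching}

For arcs $e,e'$ of $\bar F$, let $P(e,e')=1/h$ if $a_eb_{e'}\in H$, and $P(e,e')=0$ otherwise. This matrix is doubly stochastic. For a set $X$ of arcs, the Cauchy--Schwarz inequality gives
\[
\|P^{\mathsf T}\one_X\|_2^2=h^{-2}\sum_{e,e'\in X}|N_H^+(a_e)\cap N_H^+(a_{e'})|\le|X|\sqrt{|X|/L}.
\]
So for all sets $X,X'$ and all $i\ge1$,
\begin{equation}\label{eq:mix}
\sum_{e\in X,\,e'\in X'}P^i(e,e')\le\sqrt{|X||X'|}\,(|X|/L)^{1/4}.
\end{equation}

A \emph{chain} is a sequence $(e_1,\dots,e_s)$ with $P(e_i,e_{i+1})>0$ for all $i<s$. Independently for all colors and chains, sample a Poisson number of copies of the chain, with mean $\rho/(sh^{s-1})$. Each arc of $\bar F$ is visited $\rho$ times in expectation. Given a visit, its position in the chain is uniform, and the chain continues forwards according to $P$ and backwards according to $P^{\mathsf T}$.

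\emph{Trim} each sampled chain by deleting its first arc as long as that arc has its head in $Y$, and its last arc as long as that arc has its tail in $Y$. The \emph{ends} of a nonempty trimmed chain are its first head and its last tail. Its \emph{new arcs} are the arcs $a_{e_i}b_{e_{i+1}}$ between its consecutive members. Call two arcs \emph{close} if their distance along $\bar F$ is at most $d^{1/4}$. We \emph{reject} a chain in either of the following cases.
\begin{enumerate}
\item[(C1)] Before trimming, one of its arcs is close to an arc in another position of the chain, or to an arc of another sampled chain of the same color.
\item[(C2)] After trimming, it shares an end or a new arc with a trimmed sampled chain of an earlier color.
\end{enumerate}
The arcs of the remaining trimmed chains are called \emph{cuts}. Remove the cuts from $\bar F$ and add the new arcs of these chains. Deleting the remaining virtual arcs gives $F'$. The $F_c'$ are arc-disjoint partial factors. Their new ends avoid $Y$, and no vertex is a new end in two colors.

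Let $\pi^+(v)$ be the proportion of $u\in N_H^+(v)$ with $\bar F^{-1}(u)\in Y$, and let $\pi^-(v)$ be the proportion of $u\in N_H^-(v)$ with $\bar F(u)\in Y$. For an arc $e$ of $\bar F$, put
\[
\psi(e)=\one[a_e\in Y]\pi^+(a_e)+\one[b_e\in Y]\pi^-(b_e).
\]
A visit to $e$ is trimmed away with probability at most $2/s+\psi(e)$. The expected number of trimmed chains with an end at $v$ is at most $\rho(2/s+\pi^+(v)+\pi^-(v))$. By \eqref{eq:zeta}, for every $v$,
\begin{equation}\label{eq:psi}
\sum_c\rho_c\pi_c^\pm(v)\le\zeta,\qquad\sum_c\rho_c\sum_{e\in\bar F_c,\ e\ni v}\psi_c(e)=O(\zeta).
\end{equation}
By Chernoff's inequality, Property 1 at a given vertex, and the density bound of Property 2 in a given neighborhood, fail with probability at most $\exp(-d^{1/10})$.

\subsection*{The fractional transversal}

A \emph{stretch} is a path of $\bar F$ from the head of a cut to the tail of the next cut, which may be the same cut. It is \emph{bad} if it has at most $\ell^*$ arcs and lies between two distinct cuts of one chain. Give every arc weight $1/\ell^*$, and add the following weights.
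\begin{enumerate}
\item[(W1)] Spread weight $1$ uniformly over each bad stretch.
\item[(W2)] Spread weight $1$ uniformly over each cycle of $F'$ of length at most $\ell^*$ that contains a new arc and no bad stretch.
\item[(W3)] Spread weight $1$ over each cycle of $F$ of length at most $\ell^*$ that contains no cut, in proportion to $\theta+\psi(e)$.
\end{enumerate}
This is a fractional transversal. A cycle with a new arc contains a stretch between distinct cuts, since otherwise it would follow one chain to its end. So by (C1), each color puts weight $O(d^{-1/4})$ at each vertex. We now bound the expected weight of one color, conditioned on all earlier colors. Note that $1/\ell^*\le\rho/s$.

\medskip\noindent\emph{The weights (W1).}
Suppose that an arc $e$ lies in a bad stretch with at most $j$ arcs. Then some chain visits the set of arcs within distance $j$ of $e$ twice. By \eqref{eq:mix}, this has probability $O(\rho sj(j/L)^{1/4})$. Divide by $j$ and sum over dyadic $j\le2\ell^*$. By \eqref{eq:small}, the expected weight on $e$ is $O(\rho/s)$.

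\medskip\noindent\emph{The weights (W2).}
Follow $F'$ from a vertex $v$ for at most $\ell^*$ steps. At each step, \emph{query} the arc of $\bar F$ leaving the current vertex, and reveal all sampled chains through it. For each revealed chain, also examine the arcs close to its arcs. \emph{Abort} if this finds a chain not yet revealed, or if more than $s^2\log^2d$ chains have been revealed. Unless we abort, we know which revealed chains are rejected, so we know the next vertex.

The number $N$ of chains revealed by the first $j$ queries is dominated by a Poisson variable of mean $\rho j$, and $\rho\ell^*=2s\log g$. So we abort within $j$ steps with probability at most
\[
O(\rho j\cdot sd^{1/4}\rho)+e^{-\log^2d}\le\rho jd^{-1/2}.
\]

Suppose instead that we close a cycle of type (W2) within $j$ steps. Among the chains whose new arcs we used, let $\mathcal C$ be the one revealed last, say at the query $e$. We claim that \emph{$\mathcal C$ has an arc other than $e$ within distance $j$, along $\bar F$, of $v$ or of a chain revealed earlier}. If we first use $\mathcal C$ at a cut other than $e$, then we walked to that cut along $\bar F$ from $v$ or from an earlier chain. If we first use it at $e$, then, as the cycle has no bad stretch, we move forwards along $\mathcal C$ until we enter a stretch that contains $v$ or ends at a cut of another chain. The cut at the start of that stretch is as claimed.

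Let $X$ be the set of arcs queried in the first $j$ steps. Let $X'$ be the set of arcs within distance $j$ of $v$ or of a chain revealed by these queries. Then $|X|\le j$ and $|X'|=O(j(1+sN))$. At a query $e$, the conditional expected number of new chains with the property in the claim is at most
\[
\rho\sum_{1\le i<s}\ \sum_{e'}\big(P^i(e,e')+P^i(e',e)\big),
\]
where $e'$ ranges over the part of $X'$ known before the query. Sum over the queries, and use \eqref{eq:mix} and $\E(1+sN)=O(s^3)$. The probability of closing such a cycle within $j$ steps is $O(\rho s^4j(j/L)^{1/4})$.

If the exploration aborts, or closes a cycle of type (W2), at step $j$, we use $2/\max\{j,d^{1/4}\}$ as an upper bound for the weight (W2) at $v$. Otherwise that weight is zero. Summing over dyadic $j$ and using \eqref{eq:small}, this upper bound has expectation $O(\rho/s)$.

\medskip\noindent\emph{The weights (W3).}
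Let $Q$ be a cycle of $F$ with $\ell\le|Q|\le\ell^*$. By \eqref{eq:mix}, the expected number of chains visiting $Q$ is at least
\[
\rho|Q|-\rho\sum_{1\le i<s}\ \sum_{e,e'\in Q}P^i(e,e')\ge\rho|Q|/2.
\]
So no chain visits $Q$ with probability at most $1/g$. If some chain visits $Q$ but $Q$ contains no cut, then a visit to $Q$ is trimmed away or rejected. A given visit is rejected by (C1) with probability $O(s^2d^{1/4}/h+sd^{1/4}\rho)\le d^{-1/2}$.

Let $b_Q$ be the expected number of visits to $Q$ rejected by (C2), conditioned on the earlier colors. It is at most a sum over the earlier sampled chains, each of which contributes at most $d^{-1/2}$. A given vertex is an end of $O(\theta)$ earlier trimmed chains in expectation, by \eqref{eq:psi}. A given arc of $H$ is a new arc of at most $d^{-0.9}$ of them in expectation. So the sum has mean $O(\rho\theta|Q|)$. By Chernoff's inequality,
\begin{equation}\label{eq:bQ}
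b_Q=O(\rho\theta|Q|)
\end{equation}
except with probability $\exp(-d^{1/10})$. When \eqref{eq:bQ} holds, $Q$ contains no cut with conditional probability $O(\rho\sum_{e\in Q}(\theta+\psi(e)))$. The expected weight (W3) on $e\in Q$ is then $O(\rho(\theta+\psi(e)))$.

\subsection*{Conclusion}

Fix $v$, and expose the colors in order. Count the weight of a color at $v$, using the upper bound above for (W2), and omitting (W3) if \eqref{eq:bQ} fails for the cycle through $v$. Each color contributes $O(d^{-1/4})$. By the three estimates and \eqref{eq:psi}, the conditional expectations sum to at most a deterministic quantity $A=O(\sum_c\rho_c\theta_c+\zeta)$. The exponential moment proof of Chernoff's inequality shows that the total exceeds $2A+d^{-1/8}$ with probability $\exp(-\Omega(d^{1/8}))$.

We avoid these events, the failures of \eqref{eq:bQ}, and the failures of Properties 1 and 2 by the local lemma. Each has probability at most $\exp(-d^{1/10})$. Join two vertices if they are adjacent in $H$, or within distance $\ell_c^*$ along some $\bar F_c$. This graph has maximum degree $d^{O(1)}$. Because of the rule for aborting, each of our events is determined by the chains within distance $O(s_1^3\log^2d)$ of one vertex in it. Since $s_1\le d^{\gamma/100}+1$, each event is independent of all but $\exp(d^\gamma)$ others. So some outcome avoids them all, and this outcome has Properties 1--3. \qed

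\end{document}
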